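\documentclass[10pt]{amsart}
\usepackage{amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
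\newcommand{\cW}{\mathcal{W}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\defterm}[1]{\textbf{\emph{#1}}}

\begin{document}
\title{The Gelfand--Kirillov problem for finite $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the finite $W$-algebras $\U(\g,e)$ whose skew field of fractions is a Weyl skew field. This happens exactly when $\g$ has type $A$, or $e$ is regular, or $\g$ has type $B$ and $e$ is subregular. In every other case the property fails even after tensoring with a Weyl algebra. The obstruction is a function on a cover of the Slodowy slice which comes from the Weyl symmetry of a torus torsor. Zhelobenko operators show that it has even order along Poisson valuations, and the connectedness of a Spaltenstein variety shows that it is not a constant multiple of a norm.
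\end{abstract}
\maketitle

\section*{Introduction}

\subsection*{Skew fields of $W$-algebras}

Let $A_{n,s}$ be the $n$-th Weyl algebra over $\C[y_1,\dots,y_s]$. Its skew field of fractions $D_{n,s}$ is called a \emph{Weyl skew field}. Gelfand and Kirillov \cite{GK} asked whether the enveloping algebra of an algebraic Lie algebra always has such a skew field of fractions, and proved this for $\mathfrak{gl}_N$ and $\mathfrak{sl}_N$. Premet \cite{PrGK} gave a negative answer for the simple Lie algebras of types $B_n$ ($n\geq 3$), $D_n$, $E_n$ and $F_4$.

A nilpotent element $e$ of a complex simple Lie algebra $\g$ determines a \emph{finite $W$-algebra} $\U(\g,e)$, which quantizes the Slodowy slice $S$ at $e$ \cite{PrSlices,GG}. It is a Noetherian domain, so the same question can be asked for each nilpotent orbit. For regular $e$ the algebra is a polynomial ring \cite{Kostant}. Futorny, Molev and Ovsienko \cite{FMO} obtained a positive answer for all orbits in $\mathfrak{gl}_N$. Petukhov \cite{Petukhov} obtained a negative answer for the minimal orbit in the types covered by Premet, by comparing $\U(\g,e)$ with $\U\g$; a recent treatment of this comparison is \cite{Liu}. Our main result gives the answer for all orbits in all types (see Theorem~\ref{thm:main}).

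\begin{theorem}
The following conditions are equivalent.
\begin{enumerate}
\item $\Frac\U(\g,e)$ is a Weyl skew field.
\item $\Frac(\U(\g,e)\otimes A_{m,l})$ is a Weyl skew field for some $m,l\geq 0$.
\item $\g$ has type $A$, or $e$ is regular, or $\g$ has type $B_n$ with $n\geq 2$ and $e$ is subregular.
\end{enumerate}
\end{theorem}

We regard $C_2$ as $B_2$. The case $e=0$ is not excluded, but our subject is the dependence on $e$, and the enveloping algebra does not control it. For instance, the subregular $W$-algebra of $\mathfrak{so}_7$ has a Weyl skew field of fractions although $\U\mathfrak{so}_7$ does not.

\subsection*{An obstruction from a torus torsor}

Kalmykov and Safronov \cite[Sections 4 and 5]{KS} showed that parabolic restriction of Harish-Chandra bimodules becomes monoidal over generic weights, and that the Zhelobenko operators \cite{Zhelobenko,KO} make it equivariant for the Weyl symmetry. Our construction resembles the semiclassical form of this idea. For a regular semisimple $X\in\g$ with a chosen conjugate $\lambda\in\h$, the monoidal functor amounts to a torsor over the maximal torus $H$, whose points are the elements $g\in G$ with $X=g\cdot\lambda$. An involution $\sigma\in W$ acts on such elements in two ways: by a Zhelobenko operator and by Galois conjugation. The two actions differ by an element $\tau$ of $H$.

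Let $\chi$ be a root with $\sigma\chi=-\chi$. Then $\chi(\tau)$ is a rational function on $S\times_{\h/W}\h$, well defined up to norms $a\,\sigma(a)$. One may think of it as a quaternion class on the generic fiber of $S\to\h/W$. The following statement combines Propositions~\ref{prop:even} and \ref{prop:odd}.

\begin{proposition}
In characteristic zero, $\chi(\tau)$ has even order at every $\sigma$-invariant discrete valuation which is trivial on $\C(\h)$ and whose ring is closed under the Poisson bracket. If $(\g,e)$ is not listed in the theorem, then $\sigma$ and $\chi$ can be chosen so that $\chi(\tau)$ is not a product of a norm and a function on $\h$.
\end{proposition}

On an affine space with a polynomial Poisson bracket these two properties are incompatible. This is a variant of the unramified Brauer group argument of Artin and Mumford \cite{AM}, which Colliot-Th\'el\`ene, Kunyavski\u{\i}, Popov and Reichstein \cite{CKPR} applied to generic adjoint orbits. We test ramification only along valuations compatible with the bracket. Some such restriction is necessary, since generic adjoint orbits of types $C_n$ and $G_2$ are rational \cite{CKPR,AFR}. Valuations have been used to distinguish Poisson fields in \cite{HTWZ}.

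The main difficulty is that $G$ does not act on $S$. We move a valuation from the slice to the ambient adjoint orbit by averaging over $G$, in the manner of \cite{LV}. The averaging is done at a scale dictated by the Kazhdan grading, at which the correction terms in Dirac's formula are bounded. The Zhelobenko operators then force the tropical Pl\"ucker coordinates of $g$ (compare \cite{Kamnitzer}) to describe a Weyl polytope. The second half of the proposition is where the list of exceptions comes from. A related list appears in the Poisson deformation theory of slices \cite{LNSS}.

\subsection*{Passing to characteristic $p$}

Following Premet \cite{PrGK}, we reduce an isomorphism of skew fields modulo a large prime. We also retain the Poisson bracket that the center inherits from the lift to characteristic zero, as in \cite{KR,BK,Tikaradze}. This center is a finite extension of the function field of $S$, so the semiclassical obstruction applies to it, once we have bounded the relevant pole orders independently of $p$.

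\section{Background}

This section fixes notation for slices and $W$-algebras and records a lemma on valuations.

\subsection{Slodowy slices}\label{sect:slices}

Let $G$ be the simply connected Chevalley group with Lie algebra $\g$, of rank $r$. Fix a split maximal torus $H$ and a Borel subgroup $B=HN$, and let $N_-$ be the opposite unipotent subgroup. We write $W$ for the Weyl group, $\Phi$ for the roots, and $\Lambda$, $\Lambda^\vee$ for the character and cocharacter lattices. The simple root $\alpha_i$ has the standard triple $(e_i,h_i,f_i)$.

The Killing form $(-,-)$ gives a Poisson bracket on $\g$ with $\{(-,u),(-,u')\}=(-,[u,u'])$. For $u\in\g$ and a function $\varphi$ we put
\[\partial_u\varphi=\{\varphi,(-,u)\},\qquad\text{so that}\qquad(\partial_u\varphi)(X)=d\varphi_X([u,X]).\]

After conjugation we may include $e$ in an $\mathfrak{sl}_2$-triple $(e,h,f)$ defined over $\Q$ with $h\in\Lambda^\vee$. Let $\g=\bigoplus\g(i)$ be the grading by $\ad h$. The \defterm{Slodowy slice} is $S=e+\g^f$. The Kazhdan action $X\mapsto t^2\,h(t)^{-1}\cdot X$ of $\Gm$ contracts $S$ to $e$. For $u\in\g(i)$ the function $(-,u)$ on $S$ is homogeneous of degree $i+2$. A homogeneous basis $\bar z_1,\dots,\bar z_\nu$ of $\g^e$ gives coordinates $z_j=(-,\bar z_j)$ on $S$, of degrees $d_j>0$.

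We use the following facts \cite{Slodowy,PrSlices,GG}.
\begin{itemize}
\item The action map $G\times S\to\g$ is smooth.
\item The map $S\to\h/W$ has geometrically integral fibers.
\item The transverse Poisson bracket $\{-,-\}_S$ has generic rank $\nu-r$, and functions on $\h/W$ are central for it.
\end{itemize}

A field $k$ is \defterm{admissible} if its characteristic is zero or exceeds a bound depending only on $(\g,e)$. We take the bound larger than $3$ and $|W|$. We enlarge it finitely many times so that the geometric facts proved or quoted in characteristic zero remain valid over $k$. In particular,
\[\cS=S\times_{\h/W}\h^{\reg}\]
is integral, $k(\cS)$ is Galois over $k(S)$ with group $W$, and $k(\h)$ is algebraically closed in $k(\cS)$. We write $I=k(\h)^W\subset k(S)$.

Choose a basis $u_a\in\g(i_a)$ of $[f,\g]$ and abbreviate $\partial_a=\partial_{u_a}$. The slice is cut out by the equations $(X,u_a)=(e,u_a)$.

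\begin{lm}\label{lm:dirac}
There are homogeneous elements $c^{ab}\in k[S]$ of degree $-(i_a+i_b+2)$ such that, for all $\varphi,\psi\in k[\g]$, we have on $S$
\begin{equation}\label{eq:dirac}
\{\varphi,\psi\}_S=\{\varphi,\psi\}+\sum_{a,b}c^{ab}\,\partial_a\varphi\,\partial_b\psi.
\end{equation}
\end{lm}
\begin{proof}
The function $C_{ab}=(X,[u_a,u_b])$ has degree $i_a+i_b+2$. The weights of $h$ on $[f,\g]$ are symmetric about $-1$, so $\det C$ has degree zero. It is nonzero at $e$, because $\g=\g^e\oplus[f,\g]$. Hence $\det C$ is a nonzero constant, and the entries $c^{ab}$ of $C^{-1}$ are polynomials of the stated degrees. Equation \eqref{eq:dirac} is Dirac's formula for the transverse bracket.
\end{proof}

\subsection{Finite $W$-algebras}\label{sect:W}

Let $\m=\bigoplus_{i\leq-2}\g(i)$, and let $N_e$ be the unipotent group with Lie algebra $\bigoplus_{i\leq-1}\g(i)$. Set
\[\cQ=\U\g\big/\textstyle\sum_{x\in\m}\U\g\,(x-(e,x)),\qquad \U(\g,e)=\cQ^{N_e}.\]
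The product on $\U(\g,e)$ is computed on representatives in $\U\g$.

We recall the results of \cite{GG}. The action map $N_e\times S\to e+\m^\perp$ is an isomorphism. For the Kazhdan filtration we have $\gr\cQ=\C[e+\m^\perp]$ and $\gr\U(\g,e)=\C[S]$. The bracket $\{-,-\}_S$ can be computed by extending functions $N_e$-invariantly to $e+\m^\perp$, and then arbitrarily to $\g$.

Fix generators $\Theta_j\in\U(\g,e)$ with symbols $z_j$, and free generators $c_1,\dots,c_r$ of the center $\mathrm{Z}(\U\g)$, all defined over $\Q$. The $c_i$ give central elements of $\U(\g,e)$ whose symbols generate $\C[\h/W]\subset\C[S]$.

\begin{defn}
The pair $(\g,e)$ is \defterm{of Weyl type} if $\g$ has type $A$, or $e$ is regular, or $\g$ has type $B_n$ with $n\geq2$ and $e$ is subregular.
\end{defn}

\subsection{Valuations on Poisson fields}

For nonzero elements of a Poisson field put $\langle a,b\rangle=\{a,b\}/ab$. This pairing is additive in each argument with respect to multiplication.

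\begin{defn}
A \defterm{Poisson valuation} is a $\Z$-valued valuation whose ring $\cO_v$ is closed under the bracket. A real-valued valuation is \defterm{logarithmic} if $v(\{a,b\})\geq v(a)+v(b)$ for all $a,b$.
\end{defn}

By additivity of $\langle-,-\rangle$, the second condition can be checked on any subring with the given fraction field. The next lemma says that a Poisson valuation is logarithmic up to a term of rank two.

\begin{lm}\label{lm:ranktwo}
Let $v$ be a Poisson valuation on a field $M$. Suppose that $z\in M^\times$ and that the integer $v(z)$ is nonzero in $M$. Put $D=z^{-1}\{z,-\}$, and let $\varepsilon(a)=v(a)/v(z)$, an element of the prime field. Then for $a,b\in M^\times$ we have
\[v\big(\{a,b\}-\varepsilon(a)\,a\,Db+\varepsilon(b)\,b\,Da\big)\geq v(a)+v(b).\]
\end{lm}
\begin{proof}
The elements $a'=a^{v(z)}z^{-v(a)}$ and $b'=b^{v(z)}z^{-v(b)}$ are units, so $\langle a',b'\rangle\in\cO_v$. On the other hand,
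\[\langle a',b'\rangle=v(z)^2\big(\langle a,b\rangle-\varepsilon(a)\langle z,b\rangle+\varepsilon(b)\langle z,a\rangle\big).\]
Multiply by $ab$.
\end{proof}

\section{Generic parabolic restriction}

In this section we relate a torus torsor and its Weyl symmetry to the semiclassical limits of generic parabolic restriction and of the Zhelobenko operators, and prove a parity theorem. The field $k$ is admissible.

\subsection{Frames}

A semiclassical Harish-Chandra bimodule is a $G$-equivariant quasi-coherent sheaf on $\g$. Its parabolic restriction is obtained by restricting to $\fb$ and taking $N$-invariants. The map $N\times\h^{\reg}\to\h^{\reg}+\n$ is an isomorphism, so over regular weights this functor is just restriction to $\h^{\reg}$. It is therefore monoidal, as is its quantization in \cite{KS}.

Applied to the algebra of functions on $G\times\g$, the functor gives the $H$-torsor
\[G\times\h^{\reg}\longrightarrow\fX:=\g\times_{\h/W}\h^{\reg},\qquad(g,\lambda)\mapsto(g\cdot\lambda,\lambda).\]
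On $\h^{\reg}$ only the leading term of the series defining a Zhelobenko operator survives. These operators thus become the maps $(g,\lambda)\mapsto(g\dot w,w^{-1}\lambda)$, where $\dot w\in G(k)$ represents $w\in W$. The proofs below use only these explicit formulas.

\begin{defn}
A \defterm{frame} at a point $(X,\lambda)$ of $\fX$ is an element $g$ of $G$ with $X=g\cdot\lambda$.
\end{defn}

Since $H$ is split, a point with values in a local ring has a frame over that ring.

Fix an involution $\sigma\in W$ and an element $\chi\in\Z\Phi$ with $\sigma\chi=-\chi$. A \defterm{$\sigma$-point} is a point $(X,\lambda)\in\fX(F)$ over a field $F\supset k$, together with a $k$-automorphism of $F$, also written $\sigma$, which fixes $X$ and sends $\lambda$ to $\sigma\lambda$. The generic point of $\cS$ is an example. If $g$ is a frame at a $\sigma$-point, then so is $\sigma(g)\dot\sigma$. Hence
\begin{equation}\label{eq:tau}
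\sigma(g)\dot\sigma=g\tau\qquad\text{for a unique }\tau\in H(F).
\end{equation}

\begin{lm}\label{lm:frame}
Let $v\colon F^\times\to\Gamma$ be a $\sigma$-invariant valuation, trivial on $k$. The class of $v(\chi(\tau))$ in $\Gamma/2\Gamma$ is independent of $g$ and $\dot\sigma$. If $\sigma^2=1$ on $F$, then $\sigma(\chi(\tau))\in k^\times\chi(\tau)$.
\end{lm}
\begin{proof}
Changing $\dot\sigma$ multiplies $\chi(\tau)$ by an element of $k^\times$. Replacing $g$ by $gt$ replaces $\tau$ by $t^{-1}\tau\,\dot\sigma^{-1}\sigma(t)\dot\sigma$, and so divides $\chi(\tau)$ by $\chi(t)\,\sigma(\chi(t))$. If $\sigma^2=1$, then $\sigma(\tau)=\dot\sigma\tau^{-1}\dot\sigma$, which gives $\sigma(\chi(\tau))=\chi(\dot\sigma^2)\chi(\tau)$.
\end{proof}

\begin{example}\label{ex:sl2}
Let $G=\mathrm{SL}_2$ and $F=k(s,u)$, with $\sigma(s)=s$ and $\sigma(u)=-u$. Take
\[X=\begin{pmatrix}0&s\\su^2&0\end{pmatrix},\quad\lambda=\begin{pmatrix}su&0\\0&-su\end{pmatrix},\quad g_0=\begin{pmatrix}1&-1/(2u)\\u&1/2\end{pmatrix},\quad\dot\sigma=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.\]
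Then $g_0$ is a frame, and $\tau=\alpha^\vee(1/(2u))$.
\end{example}

\subsection{Zhelobenko operators}

Let $k\subset L\subset F$ be fields. Let $\lambda\in\h^{\reg}(L)$, and let $O$ be its adjoint orbit over $L$. Suppose that $g\in G(F)$ and that $X=g\cdot\lambda$ is a generic point of $O$. Thus the Poisson field $L(O)$ is a subfield of $F$.

For each $w\in W$ the map
\[N_-\times(w^{-1}\lambda+\n)\to O,\qquad(n,Y)\mapsto n\cdot Y,\]
is an open embedding, with image $N_-N\cdot w^{-1}\lambda$. We therefore have Gauss decompositions
\[g\dot w=n_wt_wu_w\in N_-HN,\qquad X=n_w\cdot Y_w,\]
where $n_w$ and $Y_w$ are defined over $L(O)$. For $y\in\n_-$ put
\[\pi^w_y=(Y_w,y)\in L(O),\qquad\pi^w_i=\pi^w_{f_i}.\]

\begin{lm}\label{lm:lie}
We have $\{\pi^w_y,\pi^w_{y'}\}=-\pi^w_{[y,y']}$.
\end{lm}
\begin{proof}
Both sides are $N_-$-invariant, so we may evaluate them at $Y\in w^{-1}\lambda+\n$. The operator $\ad Y$ is invertible on $\n$. Hence there is a unique $x\in\n$ with $[Y,y+x]\in\fb_-$.

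Pairing with $y+x$ kills $[\n_-,Y]$ and agrees with $(-,y)$ on $\n$. So $y+x$ is a gradient of $\pi^w_y$ at $Y$. Define $x'$ similarly for $y'$. Using $(\fb_-,\n_-)=(\n,\n)=0$, we find
\[(Y,[y+x,y'+x'])=([Y,y],x')=-([Y,x'],y)=([Y,y'],y)=-(Y,[y,y']).\qedhere\]
\end{proof}

In these coordinates a simple Zhelobenko operator is the Hamiltonian flow of $\log\pi^w_i$ for a constant time.

\begin{prop}\label{prop:zhelobenko}
Put $\ell=(w^{-1}\lambda,h_i)\in L^\times$. Then $\pi^w_i\neq0$, and up to a factor in $H(k)$ we have
\begin{equation}\label{eq:t}
t_{ws_i}=t_w\,\alpha_i^\vee\!\left(-\frac{\pi^w_i}{\ell\,\alpha_i(t_w)}\right).
\end{equation}
Moreover, with $D_i=(\pi_i^w)^{-1}\{\pi^w_i,-\}$, we have
\begin{equation}\label{eq:flow}
\pi^{ws_i}_y=\sum_{j=0}^3\frac{\ell^j}{j!}\,D_i^j\,\pi^w_y.
\end{equation}
\end{prop}
\begin{proof}
Let $x_i$ and $y_i$ be the root subgroups of $\pm\alpha_i$. Write $u_w=x_i(a)u'$, with $u'$ in the unipotent radical of the minimal parabolic of $\alpha_i$. Since $g\dot w\dot s_i$ lies in the big cell, $a\neq0$. From $Y_w=t_wx_i(a)u'\cdot w^{-1}\lambda$ we get
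\[\pi^w_i=-a\,\ell\,\alpha_i(t_w).\]
The identity $x_i(a)\dot s_i=y_i(a^{-1})\alpha_i^\vee(a)x_i(-a^{-1})$ in $\mathrm{SL}_2$ now gives \eqref{eq:t}. It also gives $n_{ws_i}=n_wy_i(c)$ with $c=-\ell/\pi^w_i$. Therefore
\[\pi^{ws_i}_y=(Y_w,\exp(c\ad f_i)y).\]
Expand the exponential, using $(\ad f_i)^4=0$, Lemma~\ref{lm:lie} and $D_i\pi^w_i=0$. The result is \eqref{eq:flow}.
\end{proof}

\subsection{Parity of logarithmic valuations}

\begin{thm}\label{thm:parity}
In the setting above, suppose that $(X,\lambda)$ is a $\sigma$-point. Let $v\colon F^\times\to\Gamma\subset\R$ be a $\sigma$-invariant valuation which is trivial on $L$ and logarithmic on $L(O)$. Then $v(\chi(\tau))\in2\Gamma$.
\end{thm}
\begin{proof}
The derivation $D_i$ does not decrease $v$. Thus \eqref{eq:flow} gives $v(\pi^{ws_i}_j)\geq v(\pi^w_j)$ for all $w,i,j$. Exchanging $w$ and $ws_i$ gives equality, so $v(\pi^w_j)$ is independent of $w$. Define $\eta\in\Hom(\Z\Phi,\Gamma)$ by $\langle\alpha_j,\eta\rangle=v(\pi^w_j)$.

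Let $q_w\in\Hom(\Lambda,\Gamma)\subset\Hom(\Z\Phi,\Gamma)$ be the valuation of $t_w$. Equation \eqref{eq:t} reads
\[q_{ws_i}=q_w+\langle\alpha_i,\eta-q_w\rangle\alpha_i^\vee,\qquad\text{that is,}\qquad q_{ws_i}-\eta=s_i(q_w-\eta).\]
By induction on length, $q_w-\eta=w^{-1}(q_1-\eta)$.

Comparing Gauss decompositions in \eqref{eq:tau} gives $\sigma(t_\sigma)=t_1\tau$. As $v$ is $\sigma$-invariant, we obtain
\[v(\chi(\tau))=\langle\chi,q_\sigma-q_1\rangle=-2\langle\chi,q_1-\eta\rangle.\]
The last pairing lies in $\Gamma$ because $\chi$ is in the root lattice.
\end{proof}

\section{Valuations on Slodowy slices}

We now study the function $\chi(\tau)\in k(\cS)^\times$ attached to a frame at the generic point $(X,\lambda)$ of $\cS$. We show that it is even along Poisson valuations, and construct another valuation along which it is odd.

\subsection{Poisson valuations}

For a $\Z$-valued valuation $v$ on a field containing $k(S)$, put
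\[\varrho(v)=\max_j\big(-v(z_j)/d_j\big).\]
If $v$ is trivial on $k$, a homogeneous element of $k[S]$ of degree $d$ has valuation at least $-\varrho(v)d$.

\begin{defn}
The valuation $v$ is \defterm{tame} if $\varrho(v)\leq0$, or if the maximum is attained at an index $j$ for which the integer $v(z_j)$ is nonzero in $k$.
\end{defn}

In characteristic zero every valuation is tame.

\begin{prop}\label{prop:even}
Let $M\supset k(\cS)$ be a field with a Poisson bracket extending $\{-,-\}_S$ and an automorphism extending $\sigma$. Let $L\supset k(\h)$ be a Poisson central subfield. If $v$ is a tame $\sigma$-invariant Poisson valuation on $M$ which is trivial on $L$, then $v(\chi(\tau))$ is even.
\end{prop}
\begin{proof}
Put $\varrho=\varrho(v)$. If $\varrho\leq0$, then $(X,\lambda)$ is an $\cO_v$-point of $\fX$. A frame over $\cO_v$ has $\tau\in H(\cO_v)$, and Lemma~\ref{lm:frame} finishes the proof. So assume $\varrho>0$. Let $z=(-,\bar z)$ be a coordinate, of degree $d$, with $v(z)=-\varrho d$ nonzero in $k$.

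\emph{Step 1: a valuation on $M(G)$.} Choose $\vartheta\in\Lambda^\vee\otimes\R$ such that $|\langle\alpha,\vartheta+\varrho h\rangle|\leq\varrho$ for every root $\alpha$. Choose it so that, in addition, $1$ and the values of the fundamental weights on $\vartheta$ are linearly independent over $\Q$. Then $\Z$ is a direct summand of $\Gamma=\Z+\langle\Lambda,\vartheta\rangle$, so
\begin{equation}\label{eq:summand}
\Z\cap2\Gamma=2\Z.
\end{equation}

Take a basis $m_j$ of $k[G]$ consisting of weight vectors for right translation by $H$, of weights $\mu_j$. On $M[G]$ define
\[v'\Big(\sum a_jm_j\Big)=\min_j\big(v(a_j)+\langle\mu_j,\vartheta\rangle\big).\]
The associated graded ring is $\gr_v(M)\otimes_kk[G]$, which is a domain. Hence $v'$ extends to a valuation $M(G)^\times\to\Gamma$ which restricts to $v$ on $M$. It is invariant under $\sigma$ acting on the coefficients.

Let $\partial^G_u$ be the left-invariant vector field of $u\in\g$, acting $M$-linearly. For a root vector of weight $\alpha$ it raises weights by $\alpha$. By the choice of $\vartheta$,
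\begin{equation}\label{eq:shift}
v'(\partial^G_ua)\geq v'(a)-\varrho(i+1)\qquad\text{for }u\in\g(i).
\end{equation}

Let $\gamma\in G(M(G))$ be the generic point. For $\varphi\in L[\g]$ put $\varphi'=\varphi(\gamma\cdot X)\in M[G]$. The point $\gamma\cdot X$ is generic in the orbit $O$ of $\lambda$ over $L$, so this embeds $L(O)$ in $M(G)$. We will show that $v'$ is logarithmic on $L(O)$.

\emph{Step 2: estimates from Dirac's formula.} Extend the bracket of $M$ to a $k[G]$-bilinear bracket $\{-,-\}_M$ on $M[G]$. Apply \eqref{eq:dirac} to the translates of $\varphi$ and $\psi$ by $\gamma$. The bracket on $\g$ is $G$-invariant, so
\[\{\varphi',\psi'\}_M=\{\varphi,\psi\}'+\sum c^{ab}\,\partial^G_a\varphi'\,\partial^G_b\psi'.\]
We have $v(c^{ab})\geq\varrho(i_a+i_b+2)$. Together with \eqref{eq:shift}, this gives
\begin{equation}\label{eq:compare}
v'\big(\{\varphi',\psi'\}_M-\{\varphi,\psi\}'\big)\geq v'(\varphi')+v'(\psi').
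\end{equation}

Put $D=z^{-1}\{z,-\}_M$. Applying \eqref{eq:dirac} to $z$ and the translate of $\varphi$ gives
\[D\varphi'=z^{-1}\Big(-\partial^G_{\bar z}\varphi'+\sum c^{ab}\,(X,[\bar z,u_a])\,\partial^G_b\varphi'\Big).\]
Here $\bar z\in\g(d-2)$, and $(X,[\bar z,u_a])$ has degree $d+i_a$. The first term increases $v'$ by at least $\varrho d-\varrho(d-1)=\varrho$. Each of the others increases it by at least
\[\varrho d+\varrho(i_a+i_b+2)-\varrho(d+i_a)-\varrho(i_b+1)=\varrho.\]
In particular,
\begin{equation}\label{eq:lax}
v'(D\varphi')\geq v'(\varphi').
\end{equation}

\emph{Step 3: conclusion.} With $\varepsilon$ as in Lemma~\ref{lm:ranktwo}, define $E(\sum a_jm_j)=\sum\varepsilon(a_j)a_jm_j$, where the sums run over the nonzero $a_j$. This operation does not decrease $v'$. Applying that lemma to each pair of coefficients gives
\[v'\big(\{\varphi',\psi'\}_M-E\varphi'\cdot D\psi'+E\psi'\cdot D\varphi'\big)\geq v'(\varphi')+v'(\psi').\]
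Combining this with \eqref{eq:lax} and \eqref{eq:compare}, we get
\[v'(\{\varphi,\psi\}')\geq v'(\varphi')+v'(\psi').\]
So $v'$ is logarithmic on $L(O)$.

If $g$ is a frame at $(X,\lambda)$, then $\gamma g$ is a frame at the $\sigma$-point $(\gamma\cdot X,\lambda)$, with the same $\tau$. Theorem~\ref{thm:parity} gives $v(\chi(\tau))\in2\Gamma$. By \eqref{eq:summand} this integer is even.
\end{proof}

\subsection{Spaltenstein varieties}

For a simple root $\beta$, let $P_\beta$ be the corresponding minimal parabolic and $\fu_\beta$ its nilradical. The \defterm{Spaltenstein variety} $\cP_e^\beta$ is the fiber over $e$ of $G\times^{P_\beta}\fu_\beta\to\g$.

\begin{lm}\label{lm:choice}
Suppose $(\g,e)$ is not of Weyl type. There are an involution $\sigma\in W$, a simple root $\beta$ and a root $\chi$ such that:
\begin{enumerate}
\item $\sigma\beta=-\beta$, $\sigma\chi=-\chi$, and $\langle\chi,\beta^\vee\rangle$ is odd;
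\item $\cP^\beta_e$ is nonempty and geometrically connected.
\end{enumerate}
\end{lm}
\begin{proof}
The second property persists in large characteristic, so we work over $\C$.

Suppose first that $\g$ is not of type $B$. Its diagram contains a subdiagram of type $D_4$, $C_3$ or $G_2$. Let $\sigma$ be the longest element of the corresponding subgroup of $W$; it acts by $-1$ on the span of these roots. In the subdiagram choose $\beta$ and $\chi$ as follows:
\begin{itemize}
\item for $D_4$, two adjacent simple roots;
\item for $C_3$, the two short simple roots;
\item for $G_2$, the short and the long simple root, in this order.
\end{itemize}
Then $\langle\chi,\beta^\vee\rangle$ is $-1$ or $-3$. The root $\beta$ is short, where all roots of a simply-laced system count as short.

For a short simple root, $G\times^{P_\beta}\fu_\beta$ maps properly and birationally onto the closure of the subregular orbit, and this closure is normal \cite{Broer}. The closure contains every non-regular nilpotent element. By Zariski's main theorem $\cP^\beta_e$ is nonempty and connected.

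Now let $\g=\mathfrak{so}_{2n+1}$. In the usual coordinates let $\sigma$ change the signs of $\epsilon_1$ and $\epsilon_2$,,and take $\beta=\epsilon_1-\epsilon_2$ and $\chi=\epsilon_1$. A point of $\cP^\beta_e$ is an isotropic plane $\Pi\subset\ker e$ together with a point of the Springer fiber of $e$ on $\Pi^\perp/\Pi$. Springer fibers are nonempty and connected. It therefore suffices to show the same for the projective variety of isotropic planes in $\ker e$.

For $e=0$ this variety is a homogeneous space of $G$. Otherwise choose a nonzero $w\in\ker e\cap\operatorname{im}e$; it is orthogonal to $\ker e$. If an isotropic plane $\Pi\subset\ker e$ does not contain $w$, then $\Pi+\C w$ is isotropic. So every plane is connected to one containing $w$. The isotropic planes containing $w$ form the zero locus of a quadratic form on $\mathbf{P}(\ker e/\C w)$.

The number $\dim\ker e$ of Jordan blocks is odd, and it is at least $3$ because $e$ is not regular. The rank of the form is the number of blocks of size one. The zero locus is thus nonempty, and it is connected unless there are three blocks of which exactly two have size one. That is the subregular case.
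\end{proof}

\subsection{An odd valuation}

\begin{prop}\label{prop:odd}
Let $\sigma,\beta,\chi$ be as in Lemma~\ref{lm:choice}. There is a $\sigma$-invariant valuation $v_0\colon k(\cS)^\times\to\Z$, trivial on $k$, which is even on $k(\h)^\times$ and odd on $\chi(\tau)$.
\end{prop}
\begin{proof}
We may assume that $k$ is algebraically closed. Let $\fz=\ker\beta\subset\h$, and let $(e_\beta,h_\beta,f_\beta)$ be the triple of $\beta$. Consider
\[\cW=\big\{(\gamma,\lambda_0,s,u)\in G\times\fz\times\mathbf{A}^2\ :\ X:=\gamma\cdot(\lambda_0+se_\beta+su^2f_\beta)\in S\big\},\]
and put $\lambda=\lambda_0+su\,h_\beta$. The projection $\cW\to\fz\times\mathbf{A}^2$ is a base change of $G\times S\to\g$, so it is smooth. In particular the open set where $\lambda$ is regular is dense.

Regard the matrix $g_0$ of Example~\ref{ex:sl2} as an element of the root subgroup $\mathrm{SL}_2$ of $\beta$. On the open set above, $g=\gamma g_0$ is a frame at $(X,\lambda)$. The map $(g,\lambda,u)$ identifies this open set with the product of $\Gm$ and the $H$-torsor of frames over $\cS$. Hence $\cW$ is irreducible and $k(\cS)\subset k(\cW)$.

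Next we show that the smooth subvariety $\cW_0=\{s=u=0\}$ is nonempty and irreducible. Put
\[S_\beta=S\times_\g\big(G\times^{P_\beta}(\fz\oplus\fu_\beta)\big).\]
It is smooth over $\fz$, because $G\times S\to\g$ is smooth, and it is proper over $S$. The Kazhdan action lifts to $S_\beta$, so each connected component meets the fiber $\cP^\beta_e$ over $e$. Thus $S_\beta$ is nonempty and irreducible.

Let $\fz^\circ\subset\fz$ be the open set on which no root other than $\pm\beta$ vanishes. Over $\fz^\circ$ the variety $\cW_0$ is a torsor over $S_\beta$ for the connected Levi subgroup of $P_\beta$. Since $\cW_0$ is smooth over $\fz$, this part is dense in it. The claim follows.

Let $v_0$ be the order of vanishing along $\cW_0$. The functions $s$ and $u$ are regular parameters at its generic point, and $\cW_0$ dominates $\fz$. So $v_0(u)=1$, and on $k(\h)=k(\fz)(su)$ the valuation $v_0$ is twice the order in $su$.

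The element $\sigma s_\beta\in W$ fixes $\beta$. Choose a representative $\dot w$ of it which fixes $e_\beta$; then $\dot w$ centralizes the root subgroup $\mathrm{SL}_2$. The automorphism
\[(\gamma,\lambda_0,s,u)\longmapsto(\gamma\dot w^{-1},\sigma\lambda_0,s,-u)\]
of $\cW$ fixes $X$, sends $\lambda$ to $\sigma\lambda$, and preserves $\cW_0$. It therefore extends $\sigma$ and preserves $v_0$.

For the frame $\gamma g_0$ and the representative $\dot\sigma=\dot w\dot s_\beta$, Example~\ref{ex:sl2} gives $\tau=\beta^\vee(1/(2u))$. Hence $v_0(\chi(\tau))=-\langle\chi,\beta^\vee\rangle$ is odd. By Lemma~\ref{lm:frame} the same holds for any frame over $k(\cS)$.
\end{proof}

\subsection{The Poisson obstruction}

Let $F_{m,l}=k(S)(t_1,\dots,t_{2m},y'_1,\dots,y'_l)$ be the Poisson field obtained from $k(S)$ by adjoining $m$ pairs of canonical coordinates $t$, commuting with $k(S)$, and $l$ central variables $y'$.

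\begin{thm}\label{thm:poisson}
Let $k$ be admissible, and let $M$ be a Poisson field which is a finite extension of $F_{m,l}$ of degree prime to $|W|$. Suppose $M=K(Y_1,\dots,Y_{2n})$ is purely transcendental over a subfield $K\supset I(y')$, and that:
\begin{enumerate}
\item the bracket is $K$-linear and preserves $K[Y]$;
\item the valuation attached to each irreducible polynomial in $K[Y]$ is tame.
\end{enumerate}
Then $(\g,e)$ is of Weyl type.
\end{thm}
\begin{proof}
The bracket has rank at most $2n$ on $M$, and rank $\nu-r+2m$ on $F_{m,l}$. Hence the transcendence degree of $K$ over $k$ satisfies
\[\nu+2m+l-2n\leq r+l.\]
So $K$ is algebraic over $I(y')$.

The field $\tilde F=F_{m,l}\otimes_Ik(\h)=k(\cS)(t,y')$ is Galois over $F_{m,l}$ with group $W$. By coprimality of the degrees, $\tilde M=M\otimes_Ik(\h)$ is a field, and $\delta=[\tilde M:\tilde F]$ is odd. We have $\tilde M=L(Y)$ with $L=K\otimes_Ik(\h)$. Extend the bracket $L$-linearly. The group $W$ acts on $L[Y]$ through the coefficients.

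Suppose $(\g,e)$ is not of Weyl type, and choose $\sigma$ and $\chi$ by Lemma~\ref{lm:choice}. Each irreducible polynomial of $L[Y]$ defines a Poisson valuation which is trivial on $L$. Since $L/K$ is separable, this valuation restricts to one of those in (2), so it is tame.

By Lemma~\ref{lm:frame} the divisor of $\chi(\tau)$ on $\operatorname{Spec}L[Y]$ is $\sigma$-invariant. By Proposition~\ref{prop:even} its $\sigma$-stable components have even multiplicity. The divisor therefore has the form $\Delta+\sigma\Delta$. As $L[Y]$ is factorial,
\[\chi(\tau)=c\,a\,\sigma(a)\qquad\text{with }c\in L^\times,\ a\in\tilde M^\times.\]

The norm $\Nm\colon\tilde M\to\tilde F$ commutes with $\sigma$, so
\[\chi(\tau)^\delta=\Nm(c)\,\Nm(a)\,\sigma(\Nm(a)).\]
The element $\Nm(c)$ is algebraic over $k(\h)(t,y')$. This field is algebraically closed in $\tilde F$, so it contains $\Nm(c)$.

Extend the valuation $v_0$ of Proposition~\ref{prop:odd} to $\tilde F$ by taking the minimum over the coefficients of a polynomial in $t,y'$. The extension is $\sigma$-invariant and is even on $k(\h)(t,y')^\times$. It is thus even on the right side of the last equation and odd on the left side. This is a contradiction.
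\end{proof}

\begin{cor}
Let $k=\C$. If $(\g,e)$ is not of Weyl type, then no $F_{m,l}$ is isomorphic, as a Poisson field over $\C$, to a field $\C(y_1,\dots,y_s)(Y_1,\dots,Y_{2n})$ with central $y_i$ and canonical coordinates $Y_j$.
\end{cor}
\begin{proof}
The Poisson center of the latter field is $K=\C(y)$, so it contains $I(y')$. Apply Theorem~\ref{thm:poisson} with $M=F_{m,l}$.
\end{proof}

\section{Reduction modulo $p$}

In this section we show that an isomorphism with a Weyl skew field produces the data of Theorem~\ref{thm:poisson} in large characteristic.

\subsection{The $p$-center}

Let $V$ be a discrete valuation ring of characteristic zero with uniformizer $p$ and residue field $k$. For a flat $V$-algebra $A$, the center of $A/pA$ has a Poisson bracket
\begin{equation}\label{eq:bracket}
\{a,b\}=-p^{-1}[\tilde a,\tilde b]\bmod p,
\end{equation}
where $\tilde a$ and $\tilde b$ are arbitrary lifts.

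For $x$ in a Chevalley basis put $\xi(x)=x^p-x^{[p]}$. Extend $\xi$ to a $k$-algebra map from $k[\g]=\operatorname{Sym}\g_k$ to the center of $\U\g_k$. It is equivariant for the action of $G$ on the source through the Frobenius map. We use two known facts for large $p$:
\begin{itemize}
\item $\xi$ is a Poisson map for the bracket \eqref{eq:bracket} \cite{KR};
\item $(\U\g_k)^G$ is generated by the reductions of $c_1,\dots,c_r$ \cite[\S 9.6]{Jantzen}.
\end{itemize}

For large $p$ the isomorphism $N_e\times S\cong e+\m^\perp$ and the elements $\Theta_j$ are defined over $V$. Let $U_V=\cQ_V^{N_e}$ and $U_k=\cQ_k^{N_e}$. The symbol of an invariant is an invariant function on $e+\m^\perp$, that is, a function on $S$. Hence the ordered monomials in the $\Theta_j$ form a basis of both algebras. In particular $U_k=U_V/pU_V$ and $\gr U_k=k[S]$.

These modular $W$-algebras and their $p$-centers are studied in \cite{GT}. We include a proof of the facts that we need.

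\begin{prop}\label{prop:pcenter}
The map $\xi$ induces a Poisson embedding of $k[S]$ in the center of $U_k$, with the following properties.
\begin{enumerate}
\item $\xi(z_j)$ has degree $pd_j$ and symbol $z_j^p$. Consequently $U_k$ is free over $k[S]$, with basis the ordered monomials in the $\Theta_j$ whose exponents are less than $p$.
\item $\xi(k[\h/W])$ lies in the subalgebra generated by $c_1,\dots,c_r$.
\end{enumerate}
\end{prop}
\begin{proof}
The algebra $\m$ is spanned by root vectors $x$. For these, $(e,x)\in\mathbf{F}_p$ and
\[\xi(x)-(e,x)=(x-(e,x))^p.\]
So $\xi$ induces a map $k[e+\m^\perp]\to\cQ_k$. By equivariance it sends $k[S]=k[e+\m^\perp]^{N_e}$ into $U_k$, and the image is central.

For each element $x$ of the Chevalley basis, the Kazhdan symbol of $\xi(x)$ is $x^p$. The invariant extension of $z_j$ is homogeneous and defined over $\mathbf{F}_p$, so (1) follows, as does injectivity. Part (2) holds because $\xi(k[\g]^G)\subset(\U\g_k)^G$.

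Let $\varphi,\psi\in k[\g]$ have invariant restrictions to $e+\m^\perp$. Since $U_V\to U_k$ is surjective, we may lift $\xi(\varphi)$ and $\xi(\psi)$ to elements of $\U\g_V$ whose classes lie in $U_V$. Their commutator in $\U\g_V$ represents their commutator in $U_V$. The bracket \eqref{eq:bracket} of the two classes is therefore the class of $\xi(\{\varphi,\psi\})$. By Section~\ref{sect:W}, the restriction of $\{\varphi,\psi\}$ computes the bracket on $S$.
\end{proof}

\subsection{Reduction of an isomorphism}

Put $\mathsf A=\U(\g,e)\otimes A_{m,l}$ and $\mathsf B=A_{n,s}$. Denote their central polynomial variables by $y'$ and $y$, respectively.

In characteristic $p$ the center of $\mathsf B_k$ is $Z_{\mathsf B}=k[y,Y]$, where $Y_1,\dots,Y_{2n}$ are the $p$-th powers of the Weyl generators. The algebra $\mathsf B_k$ is free of rank $p^{2n}$ over it. Similarly, $\mathsf A_k$ is free of rank $p^{\nu+2m}$ over the central polynomial ring $Z_{\mathsf A}=k[S][t,y']$, where $t$ denotes the $p$-th powers of the Weyl generators of $A_{m,l}$. Since $[\partial^p,x^p]\equiv p!\pmod{p^2}$, the Poisson field $\Frac Z_{\mathsf A}$ is $F_{m,l}$.

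The algebra $\mathsf A_k$ is a domain. Hence the $p$-adic order on $\mathsf A_V$ extends to a valuation on its skew field of fractions, with residue skew field $\Frac\mathsf A_k$. Applying \eqref{eq:bracket} to the valuation ring defines a bracket on the center of $\Frac\mathsf A_k$. The same holds for $\mathsf B$.

\begin{prop}\label{prop:reduction}
Suppose $\iota\colon\Frac\mathsf A\to\Frac\mathsf B$ is an isomorphism over $\C$. There is an integer $d_0$ such that, for every large prime $p$, there are a ring $V$ as above and a $k$-isomorphism $\bar\iota\colon\Frac\mathsf A_k\to\Frac\mathsf B_k$ with the following properties.
\begin{enumerate}
\item It preserves the brackets on the centers.
\item It sends the $c_i$ and the $y'_i$ into $k(y)$.
\item $\bar\iota(\Theta_j)=a_jb_j^{-1}$ with $a_j,b_j\in\mathsf B_k$, where $b_j$ has degree at most $d_0$ in the Weyl generators.
\end{enumerate}
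\end{prop}
\begin{proof}
Write the images of the generators under $\iota$ and $\iota^{-1}$ as fractions. Do the same for the images of the denominators which occur. The center of $\Frac\mathsf B$ is $\C(y)$, so we can also write $\iota(c_i)$ and $\iota(y'_i)$ as fractions of polynomials in $y$.

Let $R\subset\C$ be a finitely generated subring containing all the nonzero coefficients in these expressions and their inverses. After localizing, we may assume that $R$ is smooth over $\Z$. For large $p$ let $V$ be the localization of $R$ at a minimal prime over $p$. Then $\iota$ restricts to an isomorphism of the skew fields defined over $\Frac R$.

By construction $\iota(\mathsf A_V)$ lies in the $p$-adic valuation ring. This gives a homomorphism $\bar\iota\colon\mathsf A_k\to\Frac\mathsf B_k$. Each generator of $\mathsf B$ has the form $\iota(a)\iota(b)^{-1}$, with $a,b\in\mathsf A_V$ and $\iota(b)$ a $p$-adic unit. So the image of $\bar\iota$ generates $\Frac\mathsf B_k$ as a skew field.

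It follows that $\bar\iota(Z_{\mathsf A})$ is central. Inverting its nonzero elements in $\bar\iota(\mathsf A_k)$ gives a finite-dimensional division algebra, which must be all of $\Frac\mathsf B_k$. Comparing transcendence degrees, we find
\[\dim Z_{\mathsf B}=\dim\bar\iota(Z_{\mathsf A})\leq\dim Z_{\mathsf A}.\]
The same argument for $\iota^{-1}$ gives the reverse inequality, so $\bar\iota$ is injective on $Z_{\mathsf A}$. Every nonzero ideal of the domain $\mathsf A_k$ meets $Z_{\mathsf A}$ nontrivially, because $\mathsf A_k$ is finite over it. Hence $\bar\iota$ is injective.

This means that $\iota$ identifies the two $p$-adic valuations. It therefore induces an isomorphism of residue skew fields satisfying (1). Properties (2) and (3) are obtained by reducing the chosen expressions.
\end{proof}

\subsection{A bound on poles}

Use $\bar\iota$ to identify the two skew fields, and call the result $\mathsf D$. Its center is $M=K(Y)$ with $K=k(y)$. We write $\zeta_j=\xi(z_j)\in M$ for the coordinates of $S$.

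\begin{prop}\label{prop:tame}
If $p>d_0$, the valuation $v$ attached to any irreducible polynomial in $K[Y]$ is tame.
\end{prop}
\begin{proof}
Assume that $\varrho=\varrho(v)>0$, and choose $j$ with $v(\zeta_j)=-\varrho d_j$. We will show that $v(\zeta_j)\geq-d_0$. To do so we compute in two ways the determinant $\det\Theta_j$ of left multiplication by $\Theta_j$ on the $M$-vector space $\mathsf D$, which has dimension $p^{2n}$.

Let $\mathsf c(T)\in k[\zeta][T]$ be the characteristic polynomial of left multiplication by $\Theta_j$ on the free $k[\zeta]$-module $U_k$. Then $\mathsf c(\Theta_j)=0$. Give $T$ degree $d_j$, and give $\zeta_i$ degree $pd_i$. By Proposition~\ref{prop:pcenter}(1), the top-degree part of $\mathsf c$ is the characteristic polynomial of $z_j$ on $k[z]$ over $k[z^p]$. Thus
\[\mathsf c(T)=(T^p-\zeta_j)^{p^{\nu-1}}+\text{terms of degree less than }p^\nu d_j.\]

Extend $v$ to an algebraic closure of $M$, and choose $\theta$ with $\theta^p=\zeta_j$. A monomial in the $\zeta_i$ of degree $d$ has valuation at least $-\varrho d/p$, and $v(\theta)=-\varrho d_j/p$. Hence $\theta^{-p^\nu}\mathsf c(\theta T)$ has integral coefficients and reduces to $(T^p-1)^{p^{\nu-1}}$. All roots of $\mathsf c$ therefore have valuation $v(\zeta_j)/p$. The eigenvalues of $\Theta_j$ on $\mathsf D$ are among these roots, so
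\[v(\det\Theta_j)=p^{2n-1}v(\zeta_j).\]

For the second computation, use the basis $w_a$ of $\mathsf D$ given by the ordered monomials in the Weyl generators with exponents less than $p$. The matrices of $a_j$ and $b_j$ have entries in $K[Y]$. The coefficient of $w_b$ in $b_jw_a$ has degree at most $(d_0+\deg w_a-\deg w_b)/p$ in $Y$. So $\det b_j$ is a nonzero polynomial of degree at most $d_0p^{2n-1}$. It follows that
\[v(\det\Theta_j)\geq-v(\det b_j)\geq-d_0p^{2n-1}.\]
Comparing the two computations gives $-p<-d_0\leq v(\zeta_j)<0$.
\end{proof}

\section{Skew fields of $W$-algebras}

It remains to treat the pairs of Weyl type and to assemble the proof. In this section we put $I=\C(c_1,\dots,c_r)$ and $\mathsf D=\Frac\U(\g,e)$.

\subsection{Pairs of Weyl type}

If $e$ is regular, then $\U(\g,e)=\C[c_1,\dots,c_r]$ \cite{Kostant}, so $\mathsf D=D_{0,r}$. Type $A$ reduces to the theorem of Futorny, Molev and Ovsienko.

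\begin{prop}\label{prop:A}
If $\g=\mathfrak{sl}_N$, then $\mathsf D$ is a Weyl skew field.
\end{prop}
\begin{proof}
We have $\U(\mathfrak{gl}_N,e)=\U(\g,e)[z]$ with $z$ central. By \cite{FMO} its skew field of fractions $\mathsf D(z)$ is isomorphic to $D_{n,N}$ for some $n$. Let $K$ be the center of $\mathsf D$. Then $K(z)$ has transcendence degree $N$, so $K$ is algebraic over $I$.

Over an algebraically closed field of characteristic zero, the quotients of a finite $W$-algebra by central characters are domains \cite[\S\S 5--6]{PrSlices}. So $\mathsf D\otimes_II'$ is a domain for every finite extension $I'/I$. This forces $K=I$.

Thus $\mathsf D(z)$ is generated over $I(z)$ by $2n$ elements satisfying the Weyl relations. For all but finitely many $c\in\C$ they are integral for the $(z-c)$-adic valuation, whose residue skew field is $\mathsf D$. Their residues define a map from the Weyl algebra over $I$ to $\mathsf D$. This map is injective, since the Weyl algebra is simple.

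Each $\Theta_j$ is a fraction of two elements of the Weyl algebra over $I[z]$, and the denominator is nonzero at $z=c$ for almost all $c$. For such $c$ the image of the map generates $\mathsf D$. Hence $\mathsf D\cong D_{n,N-1}$.
\end{proof}

\begin{prop}\label{prop:B}
If $\g=\mathfrak{so}_{2n+1}$ and $e$ is subregular, then $\mathsf D\cong D_{1,n}$.
\end{prop}
\begin{proof}
The Jordan type of $e$ is $(2n-1,1,1)$, and the triple is centralized by a torus $T=\mathrm{SO}_2$. Write the vector representation as $E\oplus\C^2$, with $E$ irreducible for the triple. Then
\[\g=\wedge^2E\oplus(E\otimes\C^2)\oplus\mathfrak{so}_2.\]
So $S$ has $T$-invariant coordinates of degrees $2$ and $4,8,\dots,4n-4$. It has two further coordinates $z_\pm$, of degree $2n$ and weights $\pm1$. Consequently $\C[S]^T$ is a polynomial ring on generators of degrees $2,4,8,\dots,4n$.

The grading of $\g$ is even, so the generator of $\operatorname{Lie}T$ defines an element $\Theta_0\in\U(\g,e)$. The operator $\ad\Theta_0$ acts on each $T$-weight space by its weight. The symbols of $c_1,\dots,c_n$ have degrees $4,8,\dots,4n$. They are algebraically independent and Poisson central, while the symbol of $\Theta_0$ has degree $2$ and is not Poisson central. These $n+1$ symbols are therefore algebraically independent. By comparing Hilbert series, they generate $\C[S]^T$. Hence
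\[\U(\g,e)^T=\C[\Theta_0,c_1,\dots,c_n].\]

Choose weight vectors $\Theta_\pm$ with symbols $z_\pm$. The relation $[\Theta_+^{-1}\Theta_0,\Theta_+]=1$ embeds the first Weyl algebra over $I$ in $\mathsf D$. The skew field that it generates contains $\U(\g,e)^T$ and $\Theta_+$. It then contains $\Theta_-=(\Theta_-\Theta_+)\Theta_+^{-1}$. The remaining generators can be chosen $T$-invariant, so this skew field is $\mathsf D$.
\end{proof}

\subsection{The classification}

\begin{thm}\label{thm:main}
If $(\g,e)$ is of Weyl type, then $\Frac\U(\g,e)$ is a Weyl skew field. If it is not, then $\Frac(\U(\g,e)\otimes A_{m,l})$ is not isomorphic over $\C$ to $D_{n,s}$ for any $m,l,n,s\geq0$.
\end{thm}
\begin{proof}
The first assertion follows from the regular case and Propositions~\ref{prop:A} and \ref{prop:B}.

For the second, suppose that an isomorphism exists. Apply Proposition~\ref{prop:reduction} with $p>d_0$ large enough for $k$ to be admissible. Let $M=K(Y)$, with $K=k(y)$, be the center of the resulting skew field. We verify the hypotheses of Theorem~\ref{thm:poisson}.

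By Propositions~\ref{prop:pcenter} and \ref{prop:reduction}(1), $M$ contains $F_{m,l}$ as a Poisson subfield. The degree $[M:F_{m,l}]$ divides $p^{\nu+2m}$, so it is prime to $|W|$. By Propositions~\ref{prop:pcenter}(2) and \ref{prop:reduction}(2), $K$ contains $k(\h)^W$ and the $y'_i$.

The bracket preserves the center $k[y,Y]$ of $\mathsf B_k$. It is $K$-linear, because elements of $k[y]$ lift to central elements of $\mathsf B_V$. So it preserves $K[Y]$. Finally, tameness is Proposition~\ref{prop:tame}.

Theorem~\ref{thm:poisson} now shows that $(\g,e)$ is of Weyl type.
\end{proof}

\end{document}
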